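\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}

\title[Odoni's problem for alternating groups]{Odoni's problem for alternating groups and Hilbert irreducibility along backward orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 5$ we construct a rational function of degree $n$ over $\QQ$ whose arboreal Galois group is the infinite iterated wreath product of $A_n$, for a set of base points of density one. The same conclusion holds over any number field for any map with perfect monodromy group, as soon as the second iterate has the largest possible monodromy. The main tool is a version of Hilbert's irreducibility theorem that applies to all iterated preimages of a point at once. It holds for every rational function of degree at least two. The results are unconditional.
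\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a number field, let $f\in K(x)$ be of degree $n\geq2$, and write $f^k$ for the $k$-th iterate of $f$. The iterated preimages of a point $\alpha\in K$ form a rooted tree, on which the absolute Galois group of $K$ acts. Put
\[
    K_k=K(f^{-k}(\alpha)),\qquad G_k(f,\alpha)=\Gal(K_k/K).
\]
The inverse limit $G_\infty(f,\alpha)$ is called the \emph{arboreal Galois group}. Replacing $\alpha$ by a variable $t$ and $K$ by $K(t)$ gives the \emph{monodromy groups} $M_k$ and $M_\infty$. The group $M_k$ is contained in the $k$-fold wreath power $[M_1]^k$ of $M_1\leq S_n$. The group $G_k(f,\alpha)$ is a subquotient of $M_k$, and it is a subgroup if $\alpha$ is not a branch point of $f^k$.

We say that a property holds for \emph{almost all} $\alpha\in K$ if the proportion of elements of height at most $L$ that have it tends to $1$ as $L\to\infty$. For each fixed $k$, Hilbert's irreducibility theorem gives $G_k(f,\alpha)=M_k$ for almost all $\alpha$ \cite{Serre}. The exceptional set grows with $k$, and the basic question is whether anything is left in the limit.

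\begin{problem}\label{prob}
Is $G_\infty(f,\alpha)=M_\infty$ for some $\alpha\in K$? Is this so for almost all $\alpha$?
\end{problem}

In 1985, Odoni \cite{Odoni} conjectured that $[S_n]^\infty$ is the arboreal Galois group of some polynomial. Quadratic examples are studied by Stoll \cite{Stoll}. Looper \cite{Looper} treated prime degrees over $\QQ$, Kadets \cite{Kadets} and Benedetto and Juul \cite{BJ} treated many other cases, and Specter \cite{Specter} settled all degrees over all number fields. These proofs choose the map and the base point together, so as to control the prime factors of a critical orbit. Over general Hilbertian fields the conjecture fails \cite{DK}. For a given map and a general base point, the known results on the size of $G_\infty(f,\alpha)$ mostly depend on the $abc$ or Vojta conjectures, see \cite{Jones,BT}.

More is known for postcritically finite maps. Benedetto, Ghioca, Juul and Tucker \cite{BGJT} use a Frattini argument to reduce Problem~\ref{prob} to a finite level when the monodromy is a $p$-group. Bouw, Ejder and Karemaker \cite{BEK} show that $[A_n]^\infty$ is the geometric monodromy group of certain Belyi maps, and they specialize it under hypotheses on the descent and the reduction of the map and local conditions on the base point. To our knowledge, the second question of Problem~\ref{prob} has not been answered for any postcritically infinite map.

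Our first result solves Odoni's problem for all non-abelian simple alternating groups, with density one. For odd $a$, put $a^*=(-1)^{(a-1)/2}a$.

\begin{theorem}\label{thm:An}
Let $n\geq 5$.
\begin{enumerate}
\item There is a postcritically infinite $f\in\QQ(x)$ of degree $n$ such that $G_\infty(f,\alpha)=[A_n]^\infty$ for almost all $\alpha\in\QQ$.
\item If $n$ is odd, there is a monic $g\in\ZZ[x]$ of degree $n$ such that $g^k$ has Galois group $[A_n]^k$ over $\QQ(\sqrt{n^*})$ for all $k\geq1$.
\end{enumerate}
\end{theorem}

The maps in Theorem~\ref{thm:An} are obtained by making $f'$ a square, up to a constant, an idea of Hilbert \cite{Hilbert} and Mestre \cite{Mestre}. No arithmetic condition on their critical orbits is needed, because of the following criterion.

\begin{theorem}\label{thm:perfect}
Let $f\in K(x)$ be of degree $n\geq2$ and assume that $G=M_1$ is perfect. Then the following are equivalent.
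\begin{enumerate}
\item $M_2=G\wr G$.
\item For almost all $\alpha\in K$, we have $G_k(f,\alpha)=[G]^k$ for all $k\geq1$.
\end{enumerate}
\end{theorem}

Note that $[G]^\infty$ has proper closed subgroups that map onto any given $[G]^k$, so a Frattini argument is not available here. For general results on the size of the groups $M_k$ of polynomials with non-solvable monodromy, see K\"onig, Neftin and Rosenberg \cite{KNR}.

A typical polynomial has $M_\infty=[S_n]^\infty$, cf.\ \cite{Odoni,JKMT}. In this case we do not settle Problem~\ref{prob}, but we show that the index is small.

\begin{theorem}\label{thm:Sn}
Let $n\geq5$, assume that $M_\infty=[S_n]^\infty$, and let $\epsilon>0$. For almost all $\alpha\in K$ and for all $k\geq1$, the index of $G_k(f,\alpha)$ in $[S_n]^k$ is a power of $2$ not exceeding $2^{\epsilon n^k}$.
\end{theorem}

All three theorems rest on a form of Hilbert's irreducibility theorem in which nothing is assumed about $f$.

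\begin{theorem}\label{thm:HIT}
Let $f\in K(x)$ be of degree $n\geq 2$ and let $Q\in K[t,y]$ be absolutely irreducible with $\deg_yQ\geq1$. For almost all $\alpha\in K$, the following holds for all $k\geq0$. The numerator of $f^k(x)-\alpha$ is irreducible of degree $n^k$, and $Q(\beta,y)$ is irreducible over $K(\beta)$ for each of its roots $\beta$.
\end{theorem}

If $f$ is a polynomial, then Theorems~\ref{thm:perfect}--\ref{thm:HIT} also hold with $\alpha$ ranging over $\ZZ$. Jones and Levy \cite{JL} conjecture that the number of irreducible factors of $f^k(x)-\alpha$ is bounded whenever $\alpha$ is not periodic. Theorem~\ref{thm:HIT} proves this for every map and almost all base points.

We now describe the proof of Theorem~\ref{thm:HIT}. As in the proof of Hilbert's theorem by finite fields \cite{Ekedahl}, we produce Frobenius elements in all conjugacy classes. If $\alpha$ is $p$-adically close to $f^k(\eta)$, then some $k$-th preimage of $\alpha$ is close to $\eta$, and inherits its Frobenius class. When $\eta$ is preperiodic, finitely many such conditions on $\alpha$ take care of all $k$. To find suitable points $\eta$, we lift points over finite fields to preperiodic points without enlarging the residue field. The passage from one prime to many through a special point follows Zannier \cite{Zannier}, who uses torsion points on algebraic groups. In the lifting step we use a device from Lubin's proof of Sen's theorem \cite{Lubin}.

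\subsection*{Outline of the paper}
Section~\ref{sec:An} constructs the maps with alternating monodromy and deduces Theorem~\ref{thm:An} from Theorem~\ref{thm:perfect}. Theorem~\ref{thm:HIT} is proved in Section~\ref{sec:HIT}. In Section~\ref{sec:large} we pass from subtrees of bounded depth to the whole tree, and prove Theorems~\ref{thm:perfect} and~\ref{thm:Sn}.

\section{Proof of Theorem~\ref{thm:An}}\label{sec:An}
By the \emph{geometric} monodromy group of $f$ we mean the Galois group of $f(x)=t$ over $\bar K(t)$. It is a transitive normal subgroup of $M_1$. Since the affine line is simply connected, it is generated by the inertia groups over the finite branch points.

\begin{lemma}\label{lem:disc}
Let $f\in\QQ(x)$ be of degree $n$, with $f'$ a constant times a square. Assume that $f$ has a pole of odd order $a$ at $\infty$, and that its other poles are simple and are the roots of a monic separable $D\in\QQ[x]$. Then the Galois group of $f(x)=t$ over $\QQ(\sqrt{a^*\disc D})(t)$ is contained in $A_n$. (If $D=1$, put $\disc D=1$.)
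\end{lemma}

\begin{proof}
All ramification indices of $f$ are odd, so the geometric monodromy group lies in $A_n$. Hence the discriminant of $\QQ(x)/\QQ(t)$ equals some $\kappa\in\QQ^\times$ modulo squares. Over $F=\QQ((1/t))$, this extension becomes
\[
    F[x]/(D)\times F[y]/(y^a-ct)
\]
for some $c\in\QQ^\times$. The discriminant of $y^a-ct$ is $(-1)^{(a-1)/2}a^a(ct)^{a-1}$. Thus $\kappa a^*\disc D$ is a square in $F$, and therefore in $\QQ$.
\end{proof}

The next construction is a variant of that of Mestre \cite{Mestre}, who treats odd $n$ using only simple poles.

\begin{proposition}\label{prop:map}
For every $n\geq5$ there is $f_0\in\QQ(x)$ of degree $n$, with a pole of order at least $3$ at $\infty$, whose monodromy group and geometric monodromy group are both $A_n$.
\end{proposition}

\begin{proof}
If $n\leq7$, let $a=3$. Otherwise, let $a$ be a prime with $n/2<a\leq n-3$, which exists by Bertrand's postulate. Put $m=n-a\geq2$ and $d=(a-1)/2$. For distinct $x_1,\ldots,x_m$, consider
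\[
    s=u(x)+\sum_{j=1}^m\frac{r_j}{x-x_j},\qquad \deg u\leq d.
\]
The function $s^2$ has no residues provided that
\begin{equation}\label{eq:res}
    u(x_i)+\sum_{j\neq i}\frac{r_j}{x_i-x_j}=0,\qquad i=1,\ldots,m.
\end{equation}
We claim that, for $(x_1,\ldots,x_m)$ in a dense open set, this linear system has a solution with $\deg u=d$ and all $r_j\neq0$.

It suffices to prove this when the $x_i$ are independent variables. Let $e=(1,\ldots,1)$, and let $v_j$ be the vector of coefficients of $r_j$ in \eqref{eq:res}. Specialize $x_{2i}=x_{2i-1}+\delta$ and let $\delta\to0$. The vectors $\delta v_j$ with $j\leq2\lfloor m/2\rfloor$ then tend, up to sign and order, to the first $2\lfloor m/2\rfloor$ standard basis vectors. So $e,v_1,\ldots,v_m$ span the whole space, and there is a solution with $u=x^d+\text{const}$. Counting unknowns, there is also a nonzero solution with $u$ constant, and it has some $r_j\neq0$. By symmetry, no $r_j$ vanishes on all solutions. A general solution thus proves the claim.

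The tuples with $x_1,x_2$ conjugate in $\QQ(\sqrt{a^*})$ and $x_3,\ldots,x_m\in\QQ$ are Zariski dense, so we may choose one in our open set. Then $D=\prod(x-x_i)$ lies in $\QQ[x]$, and $a^*\disc D$ is a square. In terms of $h=sD$, the system \eqref{eq:res} reads $D\mid 2h'D'-hD''$. It is therefore defined over $\QQ$, and we may take $s\in\QQ(x)$. Let $f_0\in\QQ(x)$ satisfy $f_0'=s^2$. It has degree $a+m=n$, and its monodromy group lies in $A_n$ by Lemma~\ref{lem:disc}.

The geometric monodromy group contains an $a$-cycle. It is primitive: for $n\geq8$ because $a$ is a prime larger than $n/2$, and for $n=5,7$ because $n$ is prime. For $n=6$, a decomposition of $f_0$ would have a factor of degree $2$, and this would give an even ramification index. By Jordan's theorems \cite[Theorems 13.3 and 13.9]{Wielandt}, the group contains $A_n$.
\end{proof}

\begin{lemma}\label{lem:translate}
Let $f_0\in K(x)$ be of degree $n\geq2$, with geometric monodromy group $G$. For all but finitely many $c\in K$, the second iterate of $f=f_0+c$ has geometric monodromy group $G\wr G$.
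\end{lemma}

\begin{proof}
We may replace $f^2$ by $f_0\circ f$. Let $W\leq G\wr G$ be its geometric monodromy group, and let $B$ be the set of finite branch points of $f_0$. For all but finitely many $c$, the points $f_0(b+c)$, $b\in B$, are distinct and lie outside $B\cup\{\infty,f_0(\infty)\}$. The fiber of $f_0$ over such a point is unramified and contains exactly one branch point of $f$, namely $b+c$. So the inertia group there acts on a single block, as an inertia group of $f$ over $b+c$.

The elements of $W$ supported on a given block form a normal subgroup of $G$. As $W$ is transitive on the blocks, this subgroup contains an inertia group over each finite branch point of $f$. Hence it equals $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:An}]
Take $f=f_0+c$, with $f_0$ as in Proposition~\ref{prop:map} and $c$ a large integer. Then $M_1=A_n$, and $M_2=A_n\wr A_n$ by Lemma~\ref{lem:translate}, so Theorem~\ref{thm:perfect} applies. If $|z|\geq c/2$, then $2|z|\leq|f(z)|<\infty$. So the finite branch points of $f$ have infinite orbits. This proves (1).

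For (2), let $f_0(0)=0$ and $f_0'=nx^{n-3}(x-b)^2$, with $b=(n-1)(n-2)$. Then $f_0\in\ZZ[x]$ is monic, and $f_0(b)>0$. Its geometric monodromy group thus contains a $3$-cycle and an $(n-2)$-cycle. A block through a fixed point of the latter has at most $2$ or at least $n-1$ elements. Since $n$ is odd, the group is primitive, and so it contains $A_n$. By Lemma~\ref{lem:disc}, the monodromy group over $\QQ(\sqrt{n^*})$ is $A_n$. Choose $c\in\ZZ$ by Lemma~\ref{lem:translate}, put $f=f_0+c$, and choose $\alpha\in\ZZ$ by Theorem~\ref{thm:perfect}. Then $g(x)=f(x+\alpha)-\alpha$ is as required.
\end{proof}

\section{Irreducibility along backward orbits}\label{sec:HIT}

\subsection{Sieve conditions}
A \emph{sieve condition} on $K$ consists of a set $\mathcal P$ of rational primes with $\sum_{p\in\mathcal P}1/p=\infty$ and, for each $p\in\mathcal P$, an embedding $\iota_p\colon K\to\QQ_p$ and a point $\zeta_p\in\PP^1(\QQ_p)$. An element $\alpha\in K$ \emph{satisfies} it if, for at least one $p\in\mathcal P$, the points $\iota_p(\alpha)$ and $\zeta_p$ are congruent modulo $p$ but not modulo $p^2$. The condition is \emph{integral} if $\zeta_p\in\ZZ_p$ for all but finitely many $p$. A sieve condition on a finite extension of $K$ restricts to one on $K$.

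\begin{lemma}\label{lem:sieve}
A sieve condition is satisfied by almost all $\alpha\in K$. An integral one is satisfied by almost all $\alpha\in\ZZ$.
\end{lemma}

\begin{proof}
Let $S\subset\mathcal P$ be finite. The points of $\PP^1(K)$, ordered by height, are uniformly distributed in $\prod_{p\in S}\PP^1(\ZZ/p^2\ZZ)$. (This is Schanuel's theorem with congruence conditions, see \cite{Peyre}.) So the elements that fail the condition have upper density at most
\[
    \prod_{p\in S}\Big(1-\frac{p-1}{p^2+p}\Big),
\]
which tends to $0$ as $S$ grows. For integers, the Chinese remainder theorem gives the same bound with $p^2$ in the denominator.
\end{proof}

\subsection{Lifting to preperiodic points}

\begin{lemma}\label{lem:eisenstein}
Let $R$ be the ring of integers of a $p$-adic field. Assume that $\Phi\in R[[z]]$ has nonzero reduction and that $\Phi(0)$ is a uniformizer. Then $\Phi$ has a zero in the maximal ideal of a finite totally ramified extension.
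\end{lemma}

\begin{proof}
By Weierstrass preparation, $\Phi$ is a unit times a distinguished polynomial. Its constant term is a uniformizer, so it is an Eisenstein polynomial of positive degree.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $f\in K(x)$ be of degree $n\geq2$. Let $\pp$ be a prime of good reduction for $f$ that is unramified over a rational prime $p>n$. There is a finite extension $\FF_0$ of $\OO_K/\pp$ with the following property. For every finite field $\FF\supseteq\FF_0$ and every $\bar b\in\PP^1(\FF)$, there are a finite extension $F/K_\pp$ with residue field $\FF$ and a preperiodic point $b\in\PP^1(F)$ that reduces to $\bar b$.
\end{lemma}

\begin{proof}
Since $p>n$, the reduction $\bar f$ has finitely many critical points. Each of them, say $\bar c$, satisfies an equation $\bar f^i(\bar c)=\bar f^j(\bar c)$ with $i<j$. The equation $f^i=f^j$ is given by a binary form with nonzero reduction, so $\bar c$ lifts to a solution $c$ over $\bar K_\pp$. Let $F_0/K_\pp$ be a finite extension over which these finitely many preperiodic points $c$ are defined, and let $\FF_0$ be its residue field.

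Suppose first that the orbit of $\bar b$ contains a critical point, and let $\bar c=\bar f^j(\bar b)$ be the first one. Then $\bar f^j$ is unramified at $\bar b$. By Hensel's lemma, $\bar b$ lifts to a solution of $f^j(b)=c$ in the unramified extension of $F_0$ with residue field $\FF$.

Suppose now that the orbit contains no critical point. By Hensel's lemma again, it suffices to lift a periodic point of this orbit, so we assume that $\bar b$ is periodic. Let $R$ be the ring of integers of the unramified extension of $K_\pp$ with residue field $\FF$. Then $p$ is a uniformizer of $R$. After conjugating by $\PGL_2(R)$, we have $\bar b=0$, and some iterate of $f$ has an expansion $g\in R[[z]]$ with $g(0)\in pR$ and $g'(0)\in R^\times$. The map $(z,w)\mapsto(g(z),g'(z)w)$ permutes the finite set $pR/p^2R\times(R/p^2R)^\times$. Hence there is an iterate $h$ of $g$ such that
\begin{equation}\label{eq:h}
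    h^i(0)\equiv0,\qquad (h^i)'(0)\equiv1\pmod{p^2},\qquad\text{for all } i\geq0.
\end{equation}
Write $h^i(y)-h^i(z)=(y-z)D_i(y,z)$, with $D_i\in R[[y,z]]$. Telescoping gives
\[
    h^p(z)-z=(h(z)-z)\Phi(z),\qquad \Phi(z)=\sum_{i=0}^{p-1}D_i(h(z),z)\in R[[z]].
\]
By \eqref{eq:h}, $\Phi(0)\equiv\sum_i(h^i)'(0)\equiv p\pmod{p^2}$. The reduction of $h^p$ is a rational function of degree larger than $1$, so the reduction of $\Phi$ is nonzero. Lemma~\ref{lem:eisenstein} now gives a fixed point of $h^p$ that reduces to $0$ and lies in an extension with residue field $\FF$.
\end{proof}

\subsection{Specialization along the tree}
Let $E/K(t)$ be a finite Galois extension with group $\Gamma$, and assume that it is \emph{regular}, that is, $E\cap\bar K=K$. Let $\Delta\in K[t]$ be a monic polynomial that vanishes at its finite branch points. For $b\in\bar K$ with $\Delta(b)\neq0$, let $\Gamma_b\leq\Gamma$ be the decomposition group at $b$. It is the Galois group of the specialized extension of $K(b)$. Up to conjugacy, it depends only on the Galois orbit of $b$.

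\begin{proposition}\label{prop:tree}
Assume that $E$ contains the roots of $f(x)=t$. There are finitely many sieve conditions on $K$ such that every $\alpha$ satisfying them has the following properties, for all $k\geq0$.
\begin{enumerate}
\item The set $f^{-k}(\alpha)$ is a single Galois orbit of size $n^k$.
\item Each $\beta\in f^{-k}(\alpha)$ satisfies $\beta\neq\infty$, $\Delta(\beta)\neq0$ and $\Gamma_\beta=\Gamma$.
\end{enumerate}
If $f$ is a polynomial, the conditions are integral.
\end{proposition}

\begin{proof}
Choose a ring $\OO=\OO_K[1/\nu]$ over which $\Delta$ is defined and $f$ has good reduction. Enlarging $\nu$, we may assume that $E$ comes from an \'etale $\Gamma$-cover of $U=\Spec\OO[t,1/\Delta]$ that is geometrically irreducible modulo every prime of $\OO$. A point $\bar b$ of $U$ with values in a finite field $\FF$ has a Frobenius class $\Fr(\bar b,\FF)\subseteq\Gamma$. Since the cover is \'etale, we have:
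\begin{itemize}
\item[$(*)$] Let $b\in\PP^1(\bar K)$, and embed $K(b)$ in a $p$-adic field with residue field $\FF$, where $p\nmid\nu$. If $b$ reduces to $\bar b\in U(\FF)$, then $b\neq\infty$, $\Delta(b)\neq0$, and $\Gamma_b$ meets $\Fr(\bar b,\FF)$.
\end{itemize}

Let $C$ be a conjugacy class of $\Gamma$, and fix a prime $\pp$ of $\OO$ as in Lemma~\ref{lem:lift}. By the Chebotarev theorem for function fields \cite[Chapter 6]{FJ}, for every large enough $\FF\supseteq\FF_0$ there is $\bar b\in U(\FF)$ with $\Fr(\bar b,\FF)=C$. Lemma~\ref{lem:lift} and $(*)$ give a preperiodic point $\eta\in\bar K$ such that $\Delta(\eta)\neq0$ and $\Gamma_\eta$ meets $C$.

Next we apply the Chebotarev theorem over the number field $K(\eta)$. The primes whose Frobenius in $\Gamma_\eta$ lies in $C$ have positive density. This remains true if we keep only the unramified primes of degree one, not dividing $\nu$, at which $\eta$ reduces into $U$. Choose one of them above each rational prime that occurs. We obtain a set $\mathcal P$ with $\sum_{p\in\mathcal P}1/p=\infty$, and embeddings $\iota_p\colon K(\eta)\to\QQ_p$ such that $\iota_p(\eta)$ reduces to a point of $U(\FF_p)$ with Frobenius class $C$.

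Each point $\zeta$ of the \emph{finite} set $\{f^k(\eta):k\geq0\}$ defines a sieve condition, with $\zeta_p=\iota_p(\zeta)$. If $f$ is a polynomial, then $\zeta\neq\infty$, so the condition is integral. We take these conditions for all $C$ and all $\zeta$, and let $\alpha$ satisfy them.

We claim that for every $k\geq0$ and every $C$ there is $\beta\in f^{-k}(\alpha)$ such that $\beta\neq\infty$, $\Delta(\beta)\neq0$, and $\Gamma_\beta$ meets $C$. Let $p$ be a prime at which $\alpha$ satisfies the condition attached to $C$ and $\zeta=f^k(\eta)$, and view $K(\eta)$ as a subfield of $\QQ_p$. Using two elements of $\PGL_2(\ZZ_p)$, move $\eta$ to $0$ in the source and $\zeta$ to $0$ in the target. Then $f^k$ becomes a series $\phi\in z\ZZ_p[[z]]$ with nonzero reduction, and $\alpha$ becomes a uniformizer $\pi$. Apply Lemma~\ref{lem:eisenstein} to $\phi-\pi$. It gives a point $\beta\in f^{-k}(\alpha)$ that lies in a field with residue field $\FF_p$ and has the same reduction as $\eta$. The claim follows from $(*)$.

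We finish by induction on $k$. Property (1) is trivial for $k=0$. If it holds for $k$, then all points of $f^{-k}(\alpha)$ are conjugate. By the claim, each of them lies in $U$, and its decomposition group meets every conjugacy class of $\Gamma$. No proper subgroup of a finite group does so, which gives (2) for $k$. As $\Gamma$ is transitive on the roots of $f(x)=t$, each fiber $f^{-1}(\beta)$ is then a single orbit of size $n$ over $K(\beta)$. This gives (1) for $k+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:HIT}}
Let $E$ be the common splitting field of $f(x)-t$ and $Q(t,y)$ over $K(t)$, and put $K'=E\cap\bar K$. Apply Proposition~\ref{prop:tree} to $E/K'(t)$, with $\Delta$ divisible by the leading coefficient and the discriminant of $Q$ in $y$. The group $\Gamma$ is transitive on the roots of $Q$, because $Q$ is absolutely irreducible. So both irreducibility statements hold over $K'$, and hence over $K$, whenever $\alpha$ satisfies the sieve conditions. Restrict these conditions to $K$ and apply Lemma~\ref{lem:sieve}.
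\qed

\section{Large images}\label{sec:large}
For a finite group $W$, let $W^{(\infty)}$ denote the last term of its derived series. It is the largest perfect subgroup of $W$, and it is compatible with surjective homomorphisms.

\subsection{Group-theoretic lemmas}

\begin{lemma}\label{lem:blocks}
Let $N$ be a perfect normal subgroup of a finite group $A$. Let $R\leq A\wr S_m$ be normalized by $N^m$, and assume that the image of $R$ in $S_m$ has no fixed point. Then $N^m\leq R$.
\end{lemma}

\begin{proof}
Let $x,y$ lie in the $i$-th factor of $N^m$, and let $\sigma\in R$ move $i$. Then $R$ contains $[x,\sigma]=x\cdot\sigma x^{-1}\sigma^{-1}$, where $\sigma x^{-1}\sigma^{-1}$ lies in another factor. Hence $R$ contains $[[x,\sigma],y]=[x,y]$. These commutators generate the $i$-th factor.
\end{proof}

The next lemma is a variant of the lemmas of Goursat and Ribet \cite{Ribet}.

\begin{lemma}\label{lem:product}
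Let $\rho\colon W\to A$ be a homomorphism of finite groups, and put $P=W^{(\infty)}$ and $N=\rho(P)$. Assume that no proper normal subgroup of $P$ maps onto $N$. Let $H\leq W^m$ be a subgroup whose coordinate projections are normal in $W$ and whose image in $A^m$ contains $N^m$. Then $P^m\leq H$.
\end{lemma}

\begin{proof}
Replace $H$ by $H^{(\infty)}$. Then $H\leq P^m$, and its image in $A^m$ is $N^m$. Each $\pr_i(H)$ is normal in $P$ and maps onto $N$, so it equals $P$. Put $\rho_i=\rho\circ\pr_i$, and let $Z_j$ be the kernel of $\pr_j$ on $H$.

We show that $\rho_i(Z_j)=N$ for $i\neq j$. If not, there is a surjection $\psi$ from $H$ onto a simple group that factors through $\rho_i$ and is trivial on $Z_j$. Write $\psi=\phi\circ\pr_j$. The kernel of $\phi$ is a maximal normal subgroup of $P$. By assumption it does not map onto $N$, so it contains $P\cap\ker\rho$. Thus $\psi$ factors through $\rho_j$ as well. This is impossible, since $(\rho_i,\rho_j)$ maps $H$ onto $N\times N$.

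It follows that $\pr_i(Z_j)=P$ for all $j\neq i$. An iterated commutator of these groups $Z_j$ lies in their intersection, and still projects onto the perfect group $P$. So $H$ contains the $i$-th factor of $P^m$.
\end{proof}

\subsection{Technical proposition}
Put $P_j=M_j^{(\infty)}$ and $N=P_1$. Let $B_j=N^{n^{j-1}}$ be the largest perfect subgroup of the kernel of $[M_1]^j\to[M_1]^{j-1}$.

\begin{proposition}\label{prop:large}
Assume that $N$ is transitive and that $B_2\leq M_2$. Then $B_j\leq M_j$ for all $j$. Moreover, for every $r\geq2$ and almost all $\alpha\in K$, the set $f^{-k}(\alpha)$ has $n^k$ elements and
\begin{equation}\label{eq:large}
    \Gal(K_{k+r}/K_k)\geq P_r^{\,n^k},\qquad\text{for all }k\geq0.
\end{equation}
Here one copy of $P_r$ acts on $f^{-r}(\beta)$ for each $\beta\in f^{-k}(\alpha)$. If $f$ is a polynomial, the same holds for almost all $\alpha\in\ZZ$.
\end{proposition}

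\begin{proof}
We first prove \eqref{eq:large} under the additional assumption that $B_j\leq M_j$, and hence $B_j\leq P_j$, for all $j\leq r$.

Let $R$ be a normal subgroup of $P_r$ that maps onto $N$. We claim that $R=P_r$. Let $R_j$ be its image in $P_j$, so that $R_1=B_1$. If $j<r$ and $R_j\geq B_j$, then $R_j$ fixes no vertex of level $j$, and Lemma~\ref{lem:blocks} gives $R_{j+1}\geq B_{j+1}$. Thus $R_j\geq B_j$ for all $j\leq r$. Filtering by the level stabilizers, we see that $P_r/R$ has a normal series whose factors are subquotients of powers of $M_1/N$. So $P_r/R$ is both solvable and perfect, and the claim follows.

Let $E$ be the splitting field of $f^r(x)-t$ over $K(t)$. Put $K'=E\cap\bar K$ and $W=\Gal(E/K'(t))$, the geometric monodromy group of $f^r$. The image of $W$ in $M_2$ is normal and transitive, so it contains $B_2$ by Lemma~\ref{lem:blocks}. The stabilizer of a block in this image acts on the block as the geometric monodromy group of $f$. Hence that group, which is the image of $W$ in $M_1$, contains $N$. The claim now gives $W^{(\infty)}=P_r$.

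Apply Proposition~\ref{prop:tree} to $E/K'(t)$, and then Lemma~\ref{lem:sieve}. For almost all $\alpha\in K$ (and almost all $\alpha\in\ZZ$, if $f$ is a polynomial), the sets $f^{-k}(\alpha)$ have $n^k$ elements, and
\[
    \Gal\big(K'(f^{-r}(\beta))/K'(\beta)\big)=W
\]
for every iterated preimage $\beta$ of $\alpha$. Fix such an $\alpha$ and write $K'_k=K'K_k$. The group $H_k=\Gal(K'_{k+r}/K'_k)$ embeds in $W^{n^k}$, with one factor for each $\beta\in f^{-k}(\alpha)$. Its coordinate projections are normal in $W$, because $K'_k/K'(\beta)$ is Galois. By the claim, Lemma~\ref{lem:product} applies to $\rho\colon W\to M_1$, and gives
\[
    \Gal(K'_{k+1}/K'_k)\geq N^{n^k}\quad\Longrightarrow\quad H_k\geq P_r^{\,n^k}.
\]
The hypothesis holds for $k=0$. Since $P_r$ maps onto $P_2\geq B_2$, the conclusion for $k$ implies the hypothesis for $k+1$. So $H_k\geq P_r^{\,n^k}$ for all $k$. As $H_k\leq\Gal(K_{k+r}/K_k)$, we get \eqref{eq:large}.

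The additional assumption holds for $r=2$. In this case we have just shown that, for some $\alpha$ and all $j$, the kernel of $G_j(f,\alpha)\to G_{j-1}(f,\alpha)$ contains a perfect group of order $|B_j|$. Since $G_j(f,\alpha)\leq M_j$, it follows that $B_j\leq M_j$ for all $j$. Thus the additional assumption holds for every $r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:perfect}}
Since $G_2(f,\alpha)$ is a subquotient of $M_2\leq G\wr G$, (2) implies (1). Conversely, assume (1). Then Proposition~\ref{prop:large} applies with $N=G$ and $r=2$. For almost all $\alpha$, it gives $G_k(f,\alpha)\leq[G]^k$ and $\Gal(K_{k+1}/K_k)\geq G^{n^k}$ for all $k$. Comparing orders gives (2).
\qed

\subsection{Proof of Theorem~\ref{thm:Sn}}
Here $N=A_n$. Choose $r\geq2$ with $2n^{-r}\leq\epsilon$, and let $V=S_n^{\,n^{r-1}}$ be the kernel of $M_r\to M_{r-1}$. The group $P_r$ is normal in $M_r$ and contains $B_r$. It is transitive on the vertices of level $r-1$, since $P_j\geq B_j$ for all $j$. Taking commutators with transpositions, we find in $P_r$ a product of two transpositions from any two given factors of $V$. Hence $P_r\cap V$ has index at most $2$ in $V$.

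For almost all $\alpha$, we have $G_r(f,\alpha)=M_r$ by Hilbert's irreducibility theorem, and \eqref{eq:large} holds. Then, for $j>r$, the index of $\Gal(K_j/K_{j-1})$ in $S_n^{\,n^{j-1}}$ divides $2^{n^{j-r}}$. So the index of $G_k(f,\alpha)$ in $[S_n]^k$ is $2^e$, with
\[
    e\leq\sum_{r<j\leq k}n^{j-r}\leq2n^{k-r}\leq\epsilon n^k.
\]
\qed

\end{document}
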